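\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{tm}{Theorem}[section]
\newtheorem{prop}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newtheorem{rk}[tm]{Remark}
\newtheorem{ap}{Assumption}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ep}{\varepsilon}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cV}{\mathcal V}
\newcommand{\bI}{\mathbf I}

\begin{document}

\title{Invariant Measures for the Stochastic Nonlinear Schr\"odinger Equation Damped on Finitely Many Modes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the invariant measures with a finite polynomial moment for the cubic Schr\"odinger equation on an interval, when noise and damping act only on the first $N\ge2$ modes. For linear damping there is no such measure, and the time-averaged Sobolev norms of every solution with finite initial energy diverge almost surely. For Langevin damping the Gibbs measure is the only one, in both the defocusing and the focusing case. No absolute continuity or finiteness of entropy is assumed. We also show that the time averages of the spectral Galerkin scheme converge to the Gibbs average, with no relation required between the time horizon and the number of modes.
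\end{abstract}

\section{Introduction}

The long-time statistics of a randomly forced equation are described by its invariant measures, and one has to know which invariant measures exist before trying to compute them. For the stochastic nonlinear Schr\"odinger equation (NLS) with a damping term $-\alpha u$, unique ergodicity on an interval was proved by Debussche and Odasso \cite{DO}, and ergodic discretizations were constructed by Chen, Hong and Wang \cite{CHW}. Recent works treat degenerate noise on the three-dimensional torus \cite{LLS}, the whole space \cite{NP}, and damping localized in space \cite{CXZ}. In all these works the damping has infinite rank and contracts the high frequencies. It is pointed out in \cite{CHW} that ergodicity needs damping. This raises the question of how much damping is needed, and in particular of what happens if only the forced modes are damped.

For finite-dimensional systems, partial damping has been studied extensively (see \cite{CEHR,BL} and references therein). Much less is known for PDEs. Rey-Bellet and Thomas \cite{RT} proved that the Gibbs measure is invariant for a wave equation coupled to finitely many reservoir variables. Convergence to the Gibbs measure was proved for a truncated NLS in \cite{LMW}, and for the full NLS by Carlen, Fr\"ohlich and Lebowitz \cite{CFL} with a heat bath acting on all modes. We know of no published result that determines the invariant measures of the NLS when the damping has finite rank.

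In this paper, we consider the problem
\begin{equation}\label{model}
\left\{\begin{aligned}
&du=\big(i\Delta u+i\lambda|u|^2u-\alpha\,\pi_N\nabla G(u)\big)dt+\sqrt{2\alpha}\,dW,\\
&u(t,0)=u(t,\pi)=0,\qquad u(0)=u_0,
\end{aligned}\right.
\end{equation}
where $\lambda\ne0$ and $\alpha>0$. Here $\pi_N$ is the projection onto the first $N\ge2$ Dirichlet modes, $W$ is a standard Brownian motion in its range, and
\[
G=\beta H+f(M),\qquad H(u)=\tfrac12\|u_x\|_{L^2}^2-\tfrac\lambda4\|u\|_{L^4}^4,\qquad M(u)=\|u\|_{L^2}^2,
\]
with $\beta\ge0$ and $f$ a real polynomial. Two cases are of particular interest. For $\beta=0$ and linear $f$, the equation has the form
\begin{equation}\label{linear}
du=\big(i\Delta u+i\lambda|u|^2u-c\,\pi_Nu\big)dt+\sqrt{2\alpha}\,dW,
\end{equation}
which is the equation of \cite{DO,CHW} with $N$ equally forced modes and the damping removed from all other modes. For $\beta>0$, it is the NLS with a Langevin heat bath at inverse temperature $\beta$ attached to $N$ modes.

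We prove that every invariant measure of \eqref{model} on $H^s$, $s>\frac5{12}$, with a finite moment of a certain fixed order is the Gibbs measure $Z^{-1}e^{-G}du$ (Theorem \ref{main}). Thus a bath on two modes determines the statistics of infinitely many undamped ones. For \eqref{linear} the formal Gibbs measure is white noise, which does not live on $L^2$, so there is no such invariant measure for any value of $c$. It follows that every global solution has diverging time-averaged Sobolev norms (Theorem \ref{avg}), although the unforced equation is completely integrable. A deterministic effect of this kind is known for the damped Szeg\H o equation \cite{GG}.

Coupling and asymptotic strong Feller arguments are not available here, since nothing contracts. We use an entropy balance instead. In finite dimensions, the Fisher information of a stationary density equals the mean rate of volume contraction (see \cite{BBPS}). Entropy arguments also classify stationary states of lattice systems, provided their entropy per site is finite \cite{FFL}. An arbitrary invariant measure of \eqref{model} has no density, and entropy might escape to high frequencies. The main step is to show that it does not. We observe the trajectory on a short time window through white noise of intensity $\ep$, and compute the change of the mutual information as the window moves. Dispersion makes the contributions of the modes summable uniformly in $\ep$, and hypoellipticity identifies each of them as $\ep\to0$. Together with the energy balance, the resulting inequality gives an integration by parts formula along the forced modes. The nonlinearity then carries this formula to all modes.

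Several tools are borrowed. We use Duncan's formula for mutual information \cite{Du}, bias-corrected estimators in the spirit of \cite{BR}, modified energies as in \cite{CKSTT}, and the saturation idea of \cite{AS}. The proof of Lemma \ref{dense} follows the covariation method of \cite{LLS}, adapted to low regularity as in \cite{GR}. The characterization of Gibbs measures by integration by parts is classical (see \cite{AmS}).

The paper is organized as follows. Section 2 contains the notations and the main theorems. Section 3 proves the information inequality, and Section 4 derives the classification from it. Section 5 treats the Galerkin scheme and arbitrary initial data. Two lemmas are proved in the appendix.

\section{Preliminaries}

In this section we recall the local theory and state the results.

\subsection{Notations}

We extend functions on $(0,\pi)$ to odd $2\pi$-periodic functions $u=\sum_{n\in\mathbb Z}u_ne^{inx}$ and normalize the Lebesgue measure. We regard $L^2$ as a real Hilbert space with $\la u,v\ra=\mathrm{Re}\sum u_n\bar v_n$. With $\la n\ra=(1+n^2)^{1/2}$, the norm of $H^r$ is $\|u\|_r=(\sum\la n\ra^{2r}|u_n|^2)^{1/2}$. Let $e_n=\sqrt2\sin nx$, let $V_m$ be the complex span of $e_1,\dots,e_m$, and let $\pi_m$ be the projection onto $V_m$. We write
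\[
S(t)=e^{it\Delta},\qquad \cN(u)=|u|^2u,\qquad X(u)=i\Delta u+i\lambda\cN(u).
\]
The gradient, divergence and Laplacian in the directions of $V_N$ are $\nabla_N$, $\mathrm{div}_N$ and $\Delta_N$. A \emph{cylindrical} function is a $C_b^2$ function of $\pi_mu$ for some $m$. For a random variable, $|x|_q=(E|x|^q)^{1/q}$.

Replacing $u$ by $\sqrt\alpha\,u$ and rescaling $\lambda,\beta,f$, we assume $\alpha=1$ in all proofs. Throughout,
\[
\tfrac5{12}<s<\tfrac12,\qquad \sigma:=3s-1>\tfrac14 .
\]
We use the embedding $H^s\subset L^{12}$, the usual product estimates, and the Strichartz estimate given by Zygmund's $L^4$ inequality \cite{Z} and Sobolev embedding:
\begin{equation}\label{prod}
\|uv\|_{2s-\frac12}\lesssim\|u\|_s\|v\|_s,\quad \|uvw\|_\sigma\lesssim\|u\|_s\|v\|_s\|w\|_s,\quad \|S(t)u\|_{L^4([0,1];L^\infty)}\lesssim\|u\|_\sigma .
\end{equation}
Exponents denoted by $C$ depend only on $\deg f$.

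Write \eqref{model} as $du=(i\Delta u+B(u))dt+\sqrt2\,dW$, and let $z(t)=\sqrt2\int_0^tS(t-\tau)dW(\tau)$. The next proposition also holds for the variants \eqref{gauge} and \eqref{gal} below.

\begin{prop}\label{local}
\textup{(i)} For $u_0\in H^s$ there is a unique maximal mild solution in $C_tH^s\cap L^4_tL^\infty$. Its lifetime is at least $c(1+\|u_0\|_s+\sup_{[0,1]}|z|)^{-C}$. The set of $(u_0,W)$ for which it exists on $[0,T]$ is open, and on this set the solution depends smoothly on $(u_0,W)$.

\textup{(ii)} The equation $\partial_th=i\Delta h+DB(u(t))h$ has an invertible propagator $J_{\tau,t}$ on $L^2$.

\textup{(iii)} If $u$ is stationary and $E\|u(0)\|_s^p<\infty$, then
\[
R:=1+\sup_{[0,4]}\big(\|u\|_s+|z|\big)+\|u\|_{L^4([0,4];L^\infty)}
\]
has a finite moment of order $p/C$.
\end{prop}

\begin{proof}
The drift is a polynomial, and it satisfies
\begin{gather}
\|B(u)\|_\sigma\lesssim(1+\|u\|_s)^C,\qquad \|B(u)\|_s\lesssim(1+\|u\|_{L^\infty}^2)(1+\|u\|_s)^C,\label{B}\\
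\|DB(u)h\|_0\lesssim(1+\|u\|_s)^C\min\big\{(1+\|u\|_{L^\infty}^2)\|h\|_0,\ \|h\|_{L^\infty}\big\}.\label{DB}
\end{gather}
It maps $C_tH^s\cap L^4_tL^\infty$ smoothly into $L^2_tH^s$, so (i) follows by contraction. Part (ii) follows from \eqref{DB}. By \eqref{prod} and the first bound in \eqref{B}, every mild solution in $C_tH^s$ satisfies
\[
\|u\|_{L^4L^\infty}\lesssim\|u_0\|_s+\sup|z|+\int(1+\|u\|_s)^Cdt .
\]
The second bound in \eqref{B} then controls $\sup\|u\|_s$ by a polynomial in quantities of the same type. This gives (iii).
\end{proof}

\subsection{Ergodicity}

A probability measure $\nu$ on $H^s$ is \emph{invariant} if the solution with initial law $\nu$ is global and has law $\nu$ at all times. For $\beta>0$, let $\gamma$ be the Gaussian measure with formal density $\exp(-\frac\beta2\|u_x\|_0^2)$. Then $\gamma(H^r)=1$ for $r<\frac12$ and $\gamma(H^{1/2})=0$. Put
\[
\Phi(u)=-\tfrac{\beta\lambda}4\|u\|_{L^4}^4+f(M(u)),\qquad Z=\int e^{-\Phi}d\gamma .
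\]
When $Z<\infty$, the Gibbs measure is $\mu=Z^{-1}e^{-\Phi}\gamma$. The following assumption is used only for existence statements.

\begin{ap}\label{A}
$\beta>0$, and either $\lambda<0$ and $f$ is bounded below on $[0,\infty)$, or $f$ has degree at least $4$ and a positive leading coefficient.
\end{ap}

\begin{tm}\label{main}
Let $N\ge2$. There is $p<\infty$, depending only on $\deg f$, with the following properties.

\textup{(i)} If $\nu$ is an invariant measure of \eqref{model} with $\int\|u\|_s^p\,d\nu<\infty$, then $\beta>0$, $Z<\infty$ and $\nu=\mu$. In particular, \eqref{linear} has no such invariant measure.

\textup{(ii)} Under Assumption \ref{A}, $\mu$ is invariant and ergodic, and $\|u\|_s$ has finite moments of all orders under $\mu$.
\end{tm}

\begin{tm}\label{avg}
Let $N\ge2$ and $u_0\in H^s$. Almost surely on the event that the solution is global, the following hold.

\textup{(i)} If $T_k\to\infty$ and $T_k^{-1}\int_0^{T_k}\|u\|_s^p\,dt$ stays bounded, then $\beta>0$ and $T_k^{-1}\int_0^{T_k}\delta_{u(t)}dt\to\mu$ weakly as measures on $L^2$.

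\textup{(ii)} $\lim_{T\to\infty}T^{-1}\int_0^T\|u\|_{1/2}^p\,dt=\infty$. If $\beta=0$, the same holds with $\|u\|_s$ in place of $\|u\|_{1/2}$.

If $u_0\in H^1$, the solution is almost surely global for \eqref{linear}, and also under Assumption \ref{A}.
\end{tm}

\begin{rk}\rm
The condition $N\ge2$ is sharp. For $N=1$ the functions symmetric about $\pi/2$ form an invariant subspace, and the construction of Section 5 gives a second invariant measure on it. We do not exclude invariant measures with infinite $p$-th moment, we do not prove that the bound in Theorem \ref{avg}(i) holds for every initial value, and we obtain no rates.
\end{rk}

\section{Information inequality for stationary solutions}

In Sections 3 and 4, $\nu$ is an invariant measure with $\int\|u\|_s^pd\nu<\infty$, and $u$ is the stationary solution. Only finitely many powers of $R$ occur, and we take $p$ so large that they are all integrable. We set
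\[
\kappa=\int\Delta_NG\,d\nu,
\]
which is the mean rate at which the damping contracts volume.

\subsection{Removal of the resonant phase}

Let $\theta(0)$ be uniform on $\mathbb R/2\pi\mathbb Z$ and independent of $(u,W)$. Following \cite{Bo}, put
\[
\theta(t)=\theta(0)-2\lambda\int_0^tM(u)\,d\tau,\qquad v=e^{i\theta}u,\qquad w(t)=\int_0^te^{i\theta}dW .
\]
Then $(v,\theta)$ is stationary, and $w$ is a Brownian motion in $V_N$ independent of $(v(0),\theta(0))$. Since $G$ is invariant under phase rotations,
\begin{equation}\label{gauge}
dv=(i\Delta v+B(v))dt+\sqrt2\,dw,\qquad B=i\lambda\cN_*-\nabla_NG,\qquad \cN_*(v)=\cN(v)-2M(v)v .
\end{equation}
In this section and in the appendix, $B$, $J$ and $R$ refer to \eqref{gauge}. Our aim is the following bound on what the state remembers of the noise.

\begin{tm}\label{info}
For $0<\tau\le1$, we have $E\big|E[w(\tau)\mid v(\tau)]\big|^2\le2\kappa\tau^2$.
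\end{tm}

\subsection{Noisy observation of the trajectory}

Fix $\delta\in(0,1)$ and $a\in[2,3]$. Let $I=[a,a+\delta]$ and $\cH=L^2(I;L^2)$. Let $\xi$ be an independent white noise on $L^2([2,4];L^2)$. The observation on $I$ is $Y_I=v+\sqrt\ep\,\xi$, that is, the family $\la v,g\ra_\cH+\sqrt\ep\,\xi(g)$ with $g\in\cH$. Put
\[
\cG_b=\sigma\big(w(t)-w(b):t\ge b\big),\qquad \cY=\sigma(Y_I)\vee\cG_2 .
\]
Let $(v',\xi')$ be a conditionally independent copy of $(v,\xi)|_I$ given $\cY$, and let $r=v-v'$. Jointly with $\cY$, the two pairs have the same law. Hence $v'$ solves \eqref{gauge} on $I$ with the same noise as $v$, and
\begin{equation}\label{rep}
\la r,g\ra_\cH=\sqrt\ep\,\big(\xi'(g)-\xi(g)\big)\qquad\text{for deterministic }g\in\cH .
\end{equation}
If $\Lambda\in L^q$ is a function of $v|_I$, with $q<\infty$, then
\begin{equation}\label{cons}
E[\Lambda\mid Y_I]\to\Lambda\quad\text{in }L^q\text{ as }\ep\to0,
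\end{equation}
and the same holds for larger $\sigma$-fields. This is clear for bounded continuous functions of finitely many coordinates, and these are dense. In particular $\|r\|_\cH\to0$ in $L^4$.

From now on $q\ge8$ is a fixed large exponent depending on $\deg f$. Implicit constants do not depend on $\ep,\delta,a$ or on frequencies, and $o(\cdot)$ refers to $\ep\to0$ with $\delta$ fixed.

We call $F(v)=\int_I\varphi(t,v(t))dt$ \emph{admissible} if $\varphi(t,x)$ is the product of a real function of $t$ bounded by $2$ and one of
\[
\la P(x),S(t-a)h\ra,\qquad M^\perp(x):=\|x-\pi_Nx\|_0^2,\qquad \la\pi_Nx,i\cN(x)\ra ,
\]
where $P(x)\in\{x,B(x),\nabla_NG(x)\}$ and $h\in\{e_n,ie_n\}_{n\ge1}$. The gradient of $F$ at $v$ is $g(t)=\nabla\varphi(t,v(t))$, and $\|g\|_\cH\lesssim\sqrt\delta R^C$. Let $g'$ be the gradient at $v'$. The first lemma extends \eqref{rep} to these nonlinear functionals.

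\begin{lm}\label{est}
Uniformly in $a$ and in admissible $F$,
\[
F(v)-F(v')=\sqrt\ep\,\big(\xi'(g')-\xi(g)\big)+o(\sqrt\ep)\quad\text{in }L^q .
\]
In particular, $|F(v)-F(v')|_q\lesssim\sqrt{\ep\delta}$ for $\ep\le\ep_0(\delta)$.
\end{lm}

\begin{lm}\label{dense}
Almost surely, the real span of $\{J_{t,1}h:t\in[0,1],\,h\in V_N\}$ is dense in $L^2$.
\end{lm}

Both lemmas are proved in the appendix. For $h\in\{e_n,ie_n\}$, define the unit vector $h_I(t)=\delta^{-1/2}S(t-a)h$ of $\cH$. The next lemma says that the observation reveals almost nothing about the noise $\xi$ in this direction.

\begin{lm}\label{flat}
$\limsup_{\ep\to0}\big|E[\xi(h_I)\mid\cY]\big|_4\lesssim\delta$.
\end{lm}

\begin{proof}
Regard $v|_I$ as a function of $\omega=(v(0),w)$. Let $\mathcal U$ be the set of square integrable $\cH$-valued functions $U(\omega)$ such that $E[\xi(U)\mid\cY]\to0$ in $L^1$. It is a closed linear subspace.

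\textbf{Step 1.} Directions generated by the earlier noise.

For $k\in L^2([0,1];V_N)$, extended by zero, let $\omega^\eta=(v(0),w+\eta\int_0^\cdot k)$. This shift leaves the increments generating $\cG_2$ unchanged, and
\[
U_k(t):=\partial_\eta v(t;\omega^\eta)\big|_{\eta=0}=\sqrt2\,J_{1,t}\int_0^1J_{\tau,1}k(\tau)\,d\tau .
\]
Let $\Theta(\omega)$ be bounded and vanish where $\|U_k\|_\cH$ is large. Let $\psi$ be a function of the observation and of $\cG_2$, with $|\psi|\le1$. Fix $x\ne0$ and take $\eta=x\sqrt\ep$. The Cameron--Martin theorem for $w$ and the $L^1$-continuity of Cameron--Martin shifts give
\[
E\big[\Theta\,\psi(v(\omega^\eta)+\sqrt\ep\,\xi)\big]=E[\Theta\,\psi(Y_I)]+o(1).
\]
On the other hand, $v(\omega^\eta)=v+x\sqrt\ep\,U_k+o(\sqrt\ep)$ in $\cH$ almost surely. By the Cameron--Martin theorem for $\xi$, the left side therefore equals
\[
E\Big[\Theta\,\psi(Y_I)\exp\big(x\xi(U_k)-\tfrac{x^2}2\|U_k\|_\cH^2\big)\Big]+o(1).
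\]
Both errors are uniform in $\psi$. Subtract, divide by $x$, and let $\ep\to0$ and then $x\to0$. This shows that $\Theta U_k\in\mathcal U$.

Consequently, an element of $\mathcal U^\perp$ is almost surely orthogonal in $\cH$ to all $U_k$. So $\mathcal U$ contains every square integrable $U$ whose values lie in the closed span of the $U_k(\omega)$. By Lemma \ref{dense}, this span contains $t\mapsto J_{a,t}h$.

\textbf{Step 2.} Comparison with the free flow.

By \eqref{DB}, $\int_I\|DB(v)\|_{\mathcal L(L^2)}dt\lesssim\sqrt\delta R^C$. Hence this integral is at most $1$ on an event $A$ with $P(A^c)\lesssim\delta^4$. Let $U=1_A\delta^{-1/2}J_{a,\cdot}h$, which is bounded and belongs to $\mathcal U$. On $A$, the identity
\[
J_{a,t}h-S(t-a)h=\int_a^tJ_{\tau,t}DB(v(\tau))S(\tau-a)h\,d\tau
\]
and \eqref{DB} give $\|U-h_I\|_\cH\lesssim\delta R^C$. Thus $|\xi(U-h_I)|_4\lesssim\delta$. Finally, $E[\xi(U)\mid\cY]$ is bounded in $L^8$ and tends to $0$ in $L^1$, hence in $L^4$.
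\end{proof}

\begin{lm}\label{cov}
If $F$ is admissible and $\Lambda\in L^2$ is a function of $v|_I$, then
\[
\limsup_{\ep\to0}\Big|\ep^{-1}E\big[\Lambda\,(F(v)-F(v'))\la r,h_I\ra_\cH\big]-2E\big[\Lambda\la g,h_I\ra_\cH\big]\Big|\lesssim\delta^{3/2}|\Lambda|_2 .
\]
\end{lm}

\begin{proof}
By \eqref{cons} we may replace $\Lambda$ by $\hat\Lambda=E[\Lambda\mid\cY]$. By Lemma \ref{est}, \eqref{rep} and conditional independence, the first term equals
\[
2E\big[\hat\Lambda\,\xi(g)\xi(h_I)\big]-2E\big[\hat\Lambda\,\xi(g)E[\xi(h_I)\mid\cY]\big]+o(1).
\]
The first expectation tends to $E[\Lambda\la g,h_I\ra_\cH]$, since $\xi$ is independent of $v$. The second is bounded by Lemma \ref{flat} and $|\xi(g)|_4\lesssim\sqrt\delta$.
\end{proof}

\subsection{Estimate of the information flux}

Define
\[
\mathcal F_\ep(a)=\frac1{2\ep}E\int_I\la B(v)-B(v'),r\ra\,dt .
\]

\begin{prop}\label{flux}
There is $\vartheta<1$ such that $\limsup_{\ep\to0}|\mathcal F_\ep(a)+\kappa|\lesssim\delta^{1-\vartheta}$. For fixed $\delta$, $\mathcal F_\ep(a)$ is bounded uniformly in $a$ and in $\ep\le\ep_0(\delta)$.
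\end{prop}

\begin{proof}
We count time from $a$, so that $I=[0,\delta]$. We write $\tilde v_n=e^{in^2t}v_n$, and similarly for other functions.

\textbf{Step 1.} Fourier bounds in time.

For a continuous scalar process $x$ on $I$, put
\[
\hat x(j)=\frac1\delta\int_Ix(t)e^{-2\pi ijt/\delta}dt,\qquad [x]_q=\sup_{j\in\mathbb Z}\la j\ra|\hat x(j)|_q .
\]
A convolution of finitely many copies of $\la j\ra^{-1}$ is $O(\la j\ra^{-\vartheta})$ for every $\vartheta<1$. Expanding each factor in its Fourier series, we get for $1/q_0=\sum_l1/q_l$ and $\Omega\in\mathbb R$
\begin{equation}\label{osc}
\Big|\int_Ie^{i\Omega t}x_1\cdots x_k\,dt\Big|_{q_0}\lesssim\delta\la\delta\Omega\ra^{-\vartheta}\prod_l[x_l]_{q_l}.
\end{equation}

For $j\ne0$, integration by parts gives $\hat x(j)=(2\pi ij)^{-1}\int_I(e^{-2\pi ijt/\delta}-1)\,dx$. The noise cancels in $r$, and
\[
d\tilde r_n=e^{in^2t}\big(B(v)-B(v')\big)_n\,dt,\qquad dM^\perp(v)=-2\lambda\la\pi_Nv,i\cN(v)\ra\,dt .
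\]
Split $\tilde r_n=c_n+\rho_n(t)$, where $c_n$ is the mean over $I$. Lemma \ref{est} yields
\begin{equation}\label{rb}
|c_n|_q+[\tilde r_n]_q+\big[M^\perp(v)-M^\perp(v')\big]_q\lesssim\sqrt{\ep/\delta},\qquad [\rho_n]_q\lesssim\sqrt{\ep\delta}.
\end{equation}
The same integration by parts and stationarity give, for both $v$ and $v'$,
\begin{equation}\label{vb}
[\tilde v_n]_q+[M^\perp(v)]_q\lesssim1,\qquad [\tilde v_n]_4\lesssim b_n:=|v_n(0)|_4+|B(v(0))_n|_4+1_{|n|\le N}.
\end{equation}
By \eqref{B}, $\sum\la n\ra^{4\sigma}b_n^4<\infty$. Since $\sigma>\frac14$, it follows that $b\in\ell^{\varrho}$ for some $\varrho\in(1,2)$. Let $\varrho'>2$ be the conjugate exponent, and fix $\vartheta\in(\frac12,1)$ with $(2\vartheta-1)\varrho'>2$.

\textbf{Step 2.} The Hamiltonian part.

We have
\[
\cN_*(v)_{n_1}=\sum_{n_1-n_2+n_3-n_4=0}\chi\,v_{n_2}\bar v_{n_3}v_{n_4},\qquad \chi=1-1_{n_1=n_2}-1_{n_1=n_4}.
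\]
On this set, $\Omega:=n_1^2-n_2^2+n_3^2-n_4^2=2(n_1-n_2)(n_1-n_4)$. If $\chi\neq0$, then either $\Omega\ne0$ or the four indices coincide. Summing first over $n_1$ and then using Young's inequality, we find
\begin{equation}\label{sum}
\sum|\chi|\,b_{n_2}b_{n_4}\la\delta\Omega\ra^{-\vartheta}\lesssim\delta^{-\vartheta}\sum_{n_2,n_4}b_{n_2}b_{n_4}\la n_2-n_4\ra^{1-2\vartheta}\lesssim\delta^{-\vartheta}.
\end{equation}

Let $y=(v+v')/2$, and insert $v=y+r/2$ and $v'=y-r/2$. The quartic expressions of the types $\bar rr\bar yy$ and $\bar rr\bar rr$ are real, so
\[
\la i\cN_*(v)-i\cN_*(v'),r\ra=-\mathrm{Im}\sum\chi\,e^{i\Omega t}\,\overline{\tilde r_{n_1}}\,\tilde y_{n_2}\,\overline{\tilde r_{n_3}}\,\tilde y_{n_4}.
\]
Apply $\ep^{-1}E\int_Idt$ to one summand. By \eqref{osc}--\eqref{vb}, the result is $O(b_{n_2}b_{n_4}\la\delta\Omega\ra^{-\vartheta})$ uniformly in $\ep$. By \eqref{sum}, we may therefore estimate the upper limit as $\ep\to0$ term by term.

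Insert $\tilde r=c+\rho$. The terms containing a factor $\rho$ are $O(\delta\,b_{n_2}b_{n_4}\la\delta\Omega\ra^{-\vartheta})$ by \eqref{rb}. Up to $o(1)$, the remaining term is
\[
\ep^{-1}E[\Lambda\,\bar c_{n_1}\bar c_{n_3}],\qquad \Lambda=\int_Ie^{i\Omega t}\tilde v_{n_2}\tilde v_{n_4}dt,\qquad |\Lambda|_2\lesssim\delta\,b_{n_2}b_{n_4}\la\delta\Omega\ra^{-\vartheta}.
\]
The real and imaginary parts of $c_n$ are constant multiples of $\delta^{-1/2}\la r,h_I\ra_\cH=\delta^{-1}(F(v)-F(v'))$, with $F$ linear and admissible. Apply Lemma \ref{cov} to these parts. The main terms cancel, because $E[\ell_1(\xi)\ell_2(\xi)]=0$ for any two complex-linear functionals $\ell_1,\ell_2$. The error is $O(|\Lambda|_2)$. By \eqref{sum}, the Hamiltonian part of $\mathcal F_\ep$ has upper limit $O(\delta^{1-\vartheta})$ in absolute value.

\textbf{Step 3.} The damping part.

It remains to show that $\ep^{-1}E\int_I\la\nabla_NG(v)-\nabla_NG(v'),r\ra dt$ is $2\kappa+O(\delta^{1-\vartheta})$ in the limit. Write $\pi_Nr=S(t)(c+\rho(t))$, with $c$ and $\rho(t)$ in $V_N$.

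Expand $c$ in the real basis $h\in\{e_n,ie_n\}_{n\le N}$, with coefficients $\delta^{-1/2}\la r,h_I\ra_\cH$. Apply Lemma \ref{cov} with $\Lambda=1$ and $F=\int_I\la\nabla_NG(v),S(t)h\ra dt$. Since $S(t)$ is unitary on $V_N$, the contribution of $c$ is, in the limit,
\[
\frac2\delta\sum_hE\int_ID^2G(v)\big(S(t)h,S(t)h\big)dt+O(\delta)=2\kappa+O(\delta).
\]
It is also bounded uniformly in $\ep$, by Lemma \ref{est}.

For the contribution of $\rho$, fix $|n_1|\le N$ and write
\[
\nabla G(v)_{n_1}=\big(\beta n_1^2+2f'(M)-2\beta\lambda M\big)v_{n_1}-\beta\lambda\,\cN_*(v)_{n_1}.
\]
After multiplication by $e^{in_1^2t}$, the first term is a polynomial in $M^\perp$ and in the $\tilde v_n$, $|n|\le N$, and their conjugates. Telescope its difference at $v$ and $v'$. By \eqref{osc}--\eqref{vb}, it contributes $O(\ep^{-1}\delta\sqrt{\ep\delta}\sqrt{\ep/\delta})=O(\delta)$. Telescoping the second term gives the bound
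\[
\delta\sum_{n_2,n_4}|\chi|\la\delta\Omega\ra^{-\vartheta}\big(b_{n_2}b_{n_3}+b_{n_2}b_{n_4}+b_{n_3}b_{n_4}\big)\lesssim\delta^{1-\vartheta}.
\]
Here we used the factorization of $\Omega$ and the Cauchy--Schwarz inequality in each index, since $b$ and $\la n\ra^{-\vartheta}$ belong to $\ell^2$.
\end{proof}

\subsection{Proof of Theorem \ref{info}}

Let $\bI$ denote mutual information. Duncan's theorem \cite{Du} states that, for a signal $x$ independent of $\xi$ with $E\int\|x\|^2dt<\infty$ and for $Y=x+\sqrt\ep\,\xi$,
\[
\bI(x;Y_{[b,b']})=\frac1{2\ep}\int_b^{b'}E\big\|x(t)-E[x(t)\mid Y_{[b,t]}]\big\|^2dt .
\]
Its proof by Girsanov's formula is the same for Hilbert-valued signals. Reversing time gives the same formula with $Y_{[t,b']}$ in the conditioning.

We apply both formulas to $v$, conditionally on $\cG_2$. By Bayes' formula, the conditional expectations are continuous in $L^2$ with respect to $t$ and to the endpoints of the window. Hence $\bI(v;Y_{[b,b']}\mid\cG_2)$ is $C^1$ in $(b,b')$. The conditional variance of $v(t)$ given $\cY$ has mean $\frac12E\|r(t)\|_0^2$. Therefore $\mathcal I(a):=\bI(v;Y_{[a,a+\delta]}\mid\cG_2)$ satisfies
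\begin{equation}\label{der}
\mathcal I'(a)=\frac1{4\ep}E\big(\|r(a+\delta)\|_0^2-\|r(a)\|_0^2\big)=\mathcal F_\ep(a).
\end{equation}

Now take $a=2+\tau$. Let $w^*$ denote the increments of $w$ on $[2,a]$, and let $\zeta=w(a)-w(2)$. By stationarity and the chain rule,
\[
\mathcal I(2)=\bI(v|_I;Y_I\mid\cG_a)=\bI(v|_I,w^*;Y_I\mid\cG_a)=\bI(w^*;Y_I\mid\cG_a)+\mathcal I(a).
\]
The vector $\zeta$ is Gaussian with covariance $\tau\,\mathrm{Id}$ and is independent of $\cG_a$. The relative entropy of any law with respect to this Gaussian is at least $|\text{mean}|^2/2\tau$. Together with \eqref{der}, this gives
\[
\frac1{2\tau}E\big|E[\zeta\mid Y_I,\cG_a]\big|^2\le\bI(w^*;Y_I\mid\cG_a)=-\int_2^{2+\tau}\mathcal F_\ep(b)\,db .
\]
Let $\ep\to0$. By \eqref{cons}, the lower limit of the left side is at least $E|E[\zeta\mid v(a)]|^2/2\tau$. By Proposition \ref{flux} and Fatou's lemma, the upper limit of the right side is at most $\tau\kappa+O(\tau\delta^{1-\vartheta})$. Let $\delta\to0$ and use stationarity. \qed

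\section{Classification of invariant measures}

We now turn Theorem \ref{info} into integration by parts formulas. Let $\cV$ be the real vector space of sine polynomials $h$, with complex coefficients, such that
\begin{equation}\label{ibp}
\int\partial_h\phi\,d\nu=\int\phi\,\partial_hG\,d\nu\qquad\text{for all cylindrical }\phi .
\end{equation}
Differences and derivatives of $G$ along such $h$ are well defined on $H^s$. If $L\subset\cV$ is a finite-dimensional subspace, then the conditional laws of $\nu$ on the translates of $L$ have densities proportional to $e^{-G}$. Indeed, testing \eqref{ibp} with product functions shows that they solve $\nabla\varrho=-\varrho\nabla G$ in the sense of distributions.

\subsection{Integration by parts along the forced modes}

\begin{lm}\label{fisher}
For every cylindrical $\psi$ with values in $V_N$,
\[
\Big(\int\mathrm{div}_N\psi\,d\nu\Big)^2\le\kappa\int|\psi|^2d\nu .
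\]
\end{lm}

\begin{proof}
We first show that the phase carries no further information on $w$. For $k\in\mathbb Z$, let $g_k(v(0))=E[e^{ik\theta(0)}\mid v(0)]$. The increment $\theta(\tau)-\theta(0)$ is a function of $(v(0),w)$, so
\[
E[e^{ik\theta(\tau)}\mid v(0),w]=g_k(v(0))\,e^{ik(\theta(\tau)-\theta(0))}.
\]
By stationarity, this variable has the same $L^2$ norm as its projection $E[e^{ik\theta(\tau)}\mid v(\tau)]=g_k(v(\tau))$. Hence the two coincide, and $\theta(\tau)$ is conditionally independent of $w$ given $v(\tau)$. Theorem \ref{info} now gives
\[
\big|E\la e^{i\theta(\tau)}\psi(u(\tau)),w(\tau)\ra\big|\le\sqrt{2\kappa}\,\tau\,\|\psi\|_{L^2(\nu)} .
\]
We have $w(\tau)=e^{i\theta(\tau)}W(\tau)+O(\tau^{3/2})$ and $\pi_mu(\tau)=\pi_mu(0)+\sqrt2\,W(\tau)+O(\tau)$ in $L^2$. By Taylor's formula, the expectation equals $\sqrt2\,\tau\int\mathrm{div}_N\psi\,d\nu+o(\tau)$. Let $\tau\to0$.
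\end{proof}

The energy may be infinite on the support of $\nu$, but its balance still holds.

\begin{lm}\label{energy}
$\int|\nabla_NG|^2d\nu=\kappa$.
\end{lm}

\begin{proof}
Choose an even function $m\in C_b^2(\mathbb R)$ with $m(x)=x^2$ for $|x|\le1$. For $K\ge N$, let $m_K(n)=K^2m(n/K)$. On the set $n_1-n_2+n_3-n_4=0$, define
\[
q_K=\frac12\int_0^1\!\!\int_0^1m''\Big(\frac{n_1+x(n_2-n_1)+y(n_4-n_1)}K\Big)dx\,dy .
\]
This multiplier is bounded uniformly in $K$ and equals $1$ if all $|n_j|\le K$. It satisfies
\[
q_K\Omega=m_K(n_1)-m_K(n_2)+m_K(n_3)-m_K(n_4).
\]
Put
\[
H_K=\frac12\sum m_K(n)|u_n|^2+Q_K,\qquad Q_K=-\frac\lambda4\sum q_K\,\bar u_{n_1}u_{n_2}\bar u_{n_3}u_{n_4}.
\]
By the identity for $q_K\Omega$, the derivative of $Q_K$ along $i\Delta u$ cancels the derivative of the quadratic part along $i\lambda\cN(u)$. So the derivative of $H_K$ along $X$ is $\la\nabla Q_K,i\lambda\cN\ra$.

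Let $G_K=\beta H_K+f(M)$. Apply It\^o's formula to $G_K(\pi_lu)$, use stationarity, and let $l\to\infty$. This gives
\[
\int\Big(\beta\la\nabla Q_K,i\lambda\cN\ra+\Delta_NG_K-\la\nabla_NG_K,\nabla_NG\ra\Big)d\nu=0 .
\]
The function with Fourier coefficients $|u_n|$ lies in $H^s\subset L^6$. This justifies the limit in $l$. By dominated convergence, it also gives $\nabla Q_K\to-\lambda\cN(u)$ in $L^2$ and $\Delta_NG_K\to\Delta_NG$ as $K\to\infty$, with polynomial bounds in $\|u\|_s$. Since $\la\cN,i\cN\ra=0$, the lemma follows.
\end{proof}

\begin{prop}\label{low}
We have $V_N\subset\cV$, and $\int D\phi(u)X(u)\,d\nu=0$ for all cylindrical $\phi$.
\end{prop}

\begin{proof}
By Lemma \ref{fisher}, there is $g\in L^2(\nu;V_N)$ with $\int|g|^2d\nu\le\kappa$ and
\[
\int\mathrm{div}_N\psi\,d\nu=\int\la\psi,g\ra\,d\nu .
\]
By truncation we may take $\psi=\nabla_NG(\pi_mu)$. Letting $m\to\infty$ gives $\int\la\nabla_NG,g\ra d\nu=\kappa$. With Lemma \ref{energy}, we obtain $\int|g-\nabla_NG|^2d\nu\le0$. This proves the first claim. It implies that $\Delta_N\phi-\la\nabla_NG,\nabla_N\phi\ra$ has mean zero, so the second claim follows from stationarity.
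\end{proof}

\subsection{Propagation to all modes}

The following observation is also used in the appendix.

\begin{lm}\label{sat}
Let $\mathcal W\supset V_2$ be a real vector space of sine polynomials. Suppose that $ie_1^2(2h+\bar h)\in\mathcal W$ whenever $h,ih\in\mathcal W$. Then $\mathcal W$ contains all sine polynomials.
\end{lm}

\begin{proof}
If $e_n,ie_n\in\mathcal W$, then taking $h=e_n$ and $h=ie_n$ shows that $ie_1^2e_n$ and $e_1^2e_n$ lie in $\mathcal W$. Conclude by induction from $e_1^2e_n=e_n-\frac12(e_{n+2}+e_{n-2})$, where $e_0=0$ and $e_{-1}=-e_1$.
\end{proof}

\begin{prop}\label{bracket}
If $\zeta\in\cV$, then $i\cN(\zeta)\in\cV$.
\end{prop}

\begin{proof}
For $A\in\mathbb R$, put
\[
\Gamma_A(u)=G(u+A\zeta)-G(u),\qquad X_A(u)=iA\Delta\zeta+i\lambda\cN(u+A\zeta).
\]
Since $\zeta\in\cV$, the law of $u-A\zeta$ under $\nu$ is $\nu_A=e^{-\Gamma_A}\nu$. By Proposition \ref{low}, $\nu_A$ is infinitesimally invariant for the field $i\Delta u+X_A(u)$. We would like to test this property with $\phi e^{\Gamma_A}$ and read off the coefficient of $A^3$. However, $\Gamma_A$ is not differentiable along $S(t)$ on $H^s$, so we use a symmetric difference.

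\textbf{Step 1.} The test function.

The function $\Gamma_A$ is bounded on bounded sets of $H^{1/6}\subset L^3$. By \eqref{prod}, $\nabla\Gamma_A$ is a continuous polynomial map from $H^s$ to $H^{2s-1/2}$. Since $\frac12(3s-\frac12)>\frac38$, the increment $d_t(u)=\Gamma_A(S(t)u)-\Gamma_A(u)$ satisfies
\begin{equation}\label{dt}
|d_t(u)|\lesssim_A(1+\|u\|_s)^C|t|^{3/8},\qquad |t|\le1 .
\end{equation}
Let $\phi=\chi_0(\|u\|_{1/6}^2)\phi_0(u)$, where $\phi_0$ is cylindrical and $\chi_0\in C_c^\infty(\mathbb R)$. The first factor is invariant under $S(t)$, so $\dot\phi=\partial_t\phi(S(t)u)|_{t=0}$ exists. Set
\[
\psi_t=\phi\,e^{\Gamma_A}\big(1+\tfrac12d_{-t}\big).
\]
Its gradient is continuous from $H^s$ to $L^2$ and polynomially bounded. Test the invariance of $\nu_A$ with $\psi_t(S(\tau)\pi_mu)$, integrate in $\tau$, and let $m\to\infty$. We obtain
\begin{equation}\label{mild}
\int\big(\psi_t(S(t)u)-\psi_t(u)\big)d\nu_A=-\int_0^t\!\!\int\big\la\nabla\psi_t(S(\tau)u),S(\tau)X_A(u)\big\ra\,d\nu_A\,d\tau .
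\end{equation}

\textbf{Step 2.} The limit $t\to0$.

By dominated convergence, the right side of \eqref{mild} is
\[
-t\int\la\nabla\phi+\phi\nabla\Gamma_A,X_A\ra\,d\nu+o(t).
\]
Since $d_{-t}(S(t)u)=-d_t(u)$, the left side is
\[
\int\Big[\phi(S(t)u)\,e^{d_t}\big(1-\tfrac12d_t\big)-\phi(u)\big(1+\tfrac12d_{-t}\big)\Big]d\nu .
\]
The variable $d_t$ is bounded on the support of the cutoff, and $e^x(1-\frac x2)=1+\frac x2+O(x^3)$ for bounded $x$. By \eqref{dt}, the cubic remainder contributes $o(t)$, and so does $(\phi(S(t)u)-\phi(u))d_t$. Hence, for every $A$,
\begin{equation}\label{poly}
\int\Big(\dot\phi+\la\nabla\phi,X_A\ra+\phi\,\Xi_{A,t}\Big)d\nu\to0,\qquad \Xi_{A,t}=\la\nabla\Gamma_A,X_A\ra+\frac{d_t-d_{-t}}{2t}.
\end{equation}

\textbf{Step 3.} The coefficient of $A^3$.

The integral in \eqref{poly} is a polynomial in $A$ of bounded degree, so each of its coefficients tends to $0$. Let $h=i\lambda\cN(\zeta)$. The coefficient of $A^3$ in $\la\nabla\phi,X_A\ra$ is $\partial_h\phi$.

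The coefficient of $A^3$ in $\Gamma_A$ is $-\beta\lambda\la\cN(\zeta),u\ra$ plus a polynomial in $M(u)$ and $\la u,\zeta\ra$. This function is differentiable along $S(t)$. So the coefficient of $A^3$ in $\Xi_{A,t}$ converges, with polynomial bounds, to a continuous function on $H^s$. We identify the limit on smooth $u$. There $\la\nabla G,X\ra=0$, and thus
\[
\lim_{t\to0}\Xi_{A,t}=\la\nabla G(u+A\zeta)-\nabla G(u),X(u+A\zeta)\ra=-\la\nabla G(u),X(u+A\zeta)\ra .
\]
The coefficient of $A^3$ here is $-\partial_hG(u)$. Therefore $\int(\partial_h\phi-\phi\,\partial_hG)d\nu=0$. Removing the cutoff gives $h\in\cV$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(i)}

The coefficient of $t^2$ in $\cN(h+te_1)$ is $e_1^2(2h+\bar h)$. By Propositions \ref{low} and \ref{bracket} and Lemma \ref{sat}, $\cV$ contains every $V_m$. So the conditional law of $\pi_mu$ given $u^\perp=u-\pi_mu$ has density proportional to $e^{-G}$.

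If $\beta=0$, this density is invariant under unitary maps of $V_m$. Then $\int\|\pi_nu-\pi_{n-1}u\|_0^2d\nu$ is positive and independent of $n$, which contradicts $\int M\,d\nu<\infty$.

Let $\beta>0$, and let $\phi$ be bounded and continuous on $H^s$, with bounded support. Then
\[
E_\nu[\phi\mid u^\perp]=\frac1{Z_m(u^\perp)}\int(\phi e^{-\Phi})(\pi_mx+u^\perp)\,\gamma(dx),
\]
where $Z_m$ is the normalization. As $m\to\infty$, $u^\perp\to0$ in $H^s$, so the integral tends to $\int\phi e^{-\Phi}d\gamma$. The left side is a bounded reverse martingale. Choosing one $\phi$ with a positive integral, we see that $1/Z_m$ has an integrable almost sure limit. Therefore $\int\phi\,d\nu=c\int\phi e^{-\Phi}d\gamma$ with $c$ independent of $\phi$. Thus $Z<\infty$ and $\nu=\mu$. \qed

\section{Spatial semi-discretization and time averages}

In this section we obtain $\mu$ as the limit of a Galerkin scheme, and then turn to arbitrary initial data.

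\subsection{Spectral Galerkin method}

For $m\ge N$, consider the equation in $V_m$
\begin{equation}\label{gal}
du^m=\big(i\Delta u^m+i\lambda\pi_m\cN(u^m)-\nabla_NG(u^m)\big)dt+\sqrt2\,dW .
\end{equation}

\begin{tm}\label{galerkin}
Let Assumption \ref{A} hold. Let $u^m(0)=\pi_mu_0$, where the law of $u_0$ is absolutely continuous with respect to $\gamma$. For every bounded continuous $\phi$ on $H^s$,
\[
\lim_{\min(T,m)\to\infty}E\Big|\frac1T\int_0^T\phi(u^m(t))\,dt-\int\phi\,d\mu\Big|=0 .
\]
\end{tm}

\begin{proof}[Proof of Theorem \ref{main}(ii) and Theorem \ref{galerkin}]
\textbf{Step 1.} The discrete measures.

The functions $e^{-\Phi(\pi_mu)}$ are bounded in $L^2(\gamma)$. This is clear in the first case of Assumption \ref{A}. In the second case, for every $\eta>0$,
\[
\|u\|_{L^4}^4\le\|u\|_{L^\infty}^2M\lesssim\|u\|_{C^{1/3}}^{6/5}M^{7/5}\le\eta\|u\|_{C^{1/3}}^2+C_\eta M^{7/2},
\]
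and we use Fernique's theorem and Jensen's inequality. Hence the probability measures $\mu_m\propto e^{-G}du$ on $V_m$ converge weakly to $\mu$. Their moments in $H^{s'}$ are bounded uniformly in $m$ for each $s'<\frac12$.

For a large constant $c$ we have $G+c\gtrsim1+\|u\|_1^2+M^{\deg f}\gtrsim\Delta_NG$. By It\^o's formula for $G$, \eqref{gal} does not explode. The density $e^{-G}$ solves the stationary Fokker--Planck equation, so $\mu_m$ is invariant.

\textbf{Step 2.} Invariance and ergodicity of $\mu$.

Let $u^m$ be stationary with law $\mu_m$. Proposition \ref{local}(iii) with an exponent $s'>s$ bounds $\sup_{[0,T]}\|u^m\|_{s'}$ in probability, and the equation gives equicontinuity in $H^{-2}$. So the laws of $u^m$ are tight in $C([0,T];H^s)$. Every limit is a stationary solution of \eqref{model} with law $\mu$, which proves invariance. By uniqueness the whole sequence converges in law.

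If $A$ is an invariant set with $\mu(A)>0$, then $\mu(\cdot\mid A)$ is invariant and has finite moments. It equals $\mu$ by Theorem \ref{main}(i). Thus $\mu$ is ergodic.

\textbf{Step 3.} Time averages.

Let $\mathcal E_m(T)$ be the expected error for the stationary solution of \eqref{gal}. Splitting $[0,T]$ into blocks of length $T_0$ gives
\[
\mathcal E_m(T)\le\mathcal E_m(T_0)+2\|\phi\|_\infty T_0/T .
\]
By Step 2 and Birkhoff's theorem, $\lim_{T_0\to\infty}\lim_{m\to\infty}\mathcal E_m(T_0)=0$. This proves the claim for stationary data. The variables $\Phi(\pi_mu)$ are tight under $\gamma$, so $\mu_m(A_m)\to0$ implies $\gamma(\pi_m^{-1}A_m)\to0$, and hence $P(\pi_mu_0\in A_m)\to0$. Since the error is bounded, the claim holds for the given data.
\end{proof}

\subsection{Proof of Theorem \ref{avg}}

Fix $s_1\in(\frac5{12},s)$. Let $P_\tau$ be the transition kernel on $H^{s_1}$, killed at the explosion time. If $\phi\ge0$ is bounded and continuous, then $P_\tau\phi$ is lower semicontinuous by Proposition \ref{local}(i). Set all functions equal to $0$ after explosion. The bounded variables $\phi(u(t+\tau))-P_\tau\phi(u(t))$ are centered, and they are uncorrelated at times more than $\tau$ apart. So their time averages tend to $0$ almost surely. We use this for all rational $\tau$ and for a countable family of $\phi$ whose increasing limits include the indicators of all open sets.

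Along a sequence as in (i), the empirical measures are tight on $H^{s_1}$. Any limit point $\nu$ has a finite $p$-th moment and satisfies $\nu P_\tau\le\nu$ for rational $\tau$. By the lifetime bound in Proposition \ref{local}(i), $\nu P_{\tau/n}$ has mass at least $1-O(n^{-2})$. Since $\nu P_{k\tau/n}\le\nu$ for all $k$, the mass of $\nu P_\tau$ is at least $1-O(n^{-1})$ for every $n$. Thus $\nu P_\tau=\nu$, and $\nu$ is invariant by continuity of paths. Theorem \ref{main}(i) with the exponent $s_1$ proves (i).

If the averages of $\|u\|_{1/2}^p$ stayed bounded along a sequence, then (i) and lower semicontinuity would give $\mu(H^{1/2})=1$, which is false. For $\beta=0$, (i) itself excludes bounded averages of $\|u\|_s^p$. This proves (ii).

Finally, $H^1$ regularity persists up to the explosion time, because $u\in L^2_tL^\infty$. Take $\mathcal L=G+c$ under Assumption \ref{A}, and $\mathcal L=H+c(1+M^3)$ for \eqref{linear}, with $c$ large. In both cases $\mathcal L$ controls $\|u\|_1^2$, and its It\^o drift is at most a constant times $\mathcal L$. So there is no explosion. \qed

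\section{Appendix}

\subsection{The proof of Lemma \ref{est}}

We construct a $\cY$-measurable estimator of $F(v)$. Time is counted from $a$, and $z(t)=\sqrt2\int_0^tS(t-\tau)dw(\tau)$ is then $\cG_2$-measurable. In this proof, constants may depend on $\delta$.

Admissible integrands are polynomials of bounded degree. By H\"older's inequality and the embeddings $H^s\subset L^{12}$ and $H^{1/12}\subset L^{12/5}$, they satisfy
\begin{align}
|D^k\varphi(t,x)(h_1,\dots,h_k)|&\lesssim(1+\|x\|_s)^C\|h_1\|_0\prod_{l\ge2}\|h_l\|_{L^\infty},\label{a1}\\
|D^2\varphi(t,x)(h_1,h_2)|&\lesssim(1+\|x\|_s)^C\|h_1\|_0\|h_2\|_{1/12}.\label{a2}
\end{align}

\textbf{Step 1.} Bias.

Let $K=\lceil\ep^{-2/3}\rceil$ and $L=\lceil\ep^{-3/10}\rceil$. Divide $I$ into $L$ equal intervals $I_l$. Let $P$ be the orthogonal projection of $\cH$ onto the span of the orthonormal functions
\[
(L/\delta)^{1/2}1_{I_l}(t)S(t)h,\qquad 1\le l\le L,\quad h\in\{e_n,ie_n\}_{n\le K}.
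\]
Put $Qx=z+P(x-z)$, so that $\sup_t\|Qv\|_s\lesssim R$. By \eqref{B}, $S(-t)(v-z)$ is Lipschitz in $H^\sigma$ with constant $O(R^C)$. Hence
\[
\sup_t\|v-Qv\|_{\iota}\lesssim R^C\big(K^{\iota-s}+L^{-1}\big),\qquad \iota\in\{0,\tfrac1{12}\}.
\]
The last factor is $o(\ep^{5/18})$ for $\iota=0$ and $O(\ep^{2/9})$ for $\iota=\frac1{12}$. Define
\[
F_P(x)=F(Qx)+DF(Qx)(x-Qx).
\]
Its gradient at $v$ is $\nabla F(Qv)+PD^2F(Qv)(v-Qv)$. Since $\frac5{18}+\frac29=\frac12$, \eqref{a2} gives
\begin{equation}\label{bias}
|F(v)-F_P(v)|\le R^Co(\sqrt\ep),\qquad \|\nabla F_P(v)-g\|_\cH\le R^Co(1).
\end{equation}

\textbf{Step 2.} Fluctuation.

For $k\ge2$, $D^kF_P(v)$ is a sum of terms of two types. The first type is $D^kF(Qv)$ with at least $k-1$ arguments projected by $P$. The second is $D^{k+1}F(Qv)(P\cdot,\dots,P\cdot,v-Qv)$, which is the derivative at $\eta=0$ of the polynomial $\eta\mapsto D^kF(Qv+\eta(v-Qv))(P\cdot,\dots,P\cdot)$. The basis functions of the range of $P$ have size $O(\sqrt L)$ in $L^\infty$, and those with different $l$ have disjoint supports. Summing \eqref{a1} over this basis, we get for both types
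\[
\|D^kF_P(v)\|_{HS}^2\lesssim R^C(KL)^{k-1}.
\]

Given $z$, $F_P$ is a polynomial in finitely many coordinates of $x\in\cH$. Let $\hat F=(e^{-\ep\Delta_\cH/2}F_P)(Y_I)$ be its Wick-ordered version, where $\Delta_\cH$ is the Laplacian in these coordinates. Then $\hat F$ is $\cY$-measurable. Conditionally on $(v,z)$, its Wiener chaos expansion is
\[
\hat F=F_P(v)+\sqrt\ep\,\xi(\nabla F_P(v))+\sum_{k\ge2}\frac{\ep^{k/2}}{k!}\,\mathsf I_k\big(D^kF_P(v)\big),
\]
where $\mathsf I_k$ is the $k$-fold Wiener integral with respect to $\xi$. By hypercontractivity, the finite sum over $k\ge2$ is $O\big(\sqrt\ep\sum_k(\ep KL)^{(k-1)/2}\big)$ in $L^q$. This is $o(\sqrt\ep)$, because $\ep KL\lesssim\ep^{1/30}$.

Together with \eqref{bias}, we obtain $\hat F=F(v)+\sqrt\ep\,\xi(g)+o(\sqrt\ep)$ in $L^q$. The same expansion holds for $(v',\xi')$ with the same $\hat F$. Subtracting the two proves the lemma. \qed

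\subsection{The proof of Lemma \ref{dense}}

Write $J_t=J_{0,t}$. Let $\mathcal R$ be the closed real span of $\{J_t^{-1}h:t\in[0,1],\,h\in V_N\}$. Since $J_{t,1}=J_1J_t^{-1}$, we have to show that $\mathcal R=L^2$. Call a continuous polynomial map $P:H^s\to L^2$ \emph{reachable} if almost surely $J_t^{-1}P(v(t))\in\mathcal R$ for all $t\in[0,1]$. Reachable maps form a real vector space containing all such maps with values in $V_N$.

\textbf{Step 1.} If $P$ is reachable and $e\in V_N$, then $DP(\cdot)e$ is reachable.

By \eqref{DB}, $K_t=J_t^{-1}S(t)$ is adapted, continuous and of finite variation in operator norm. By \eqref{B}, $\tilde v(t)=S(-t)v(t)$ is the sum of $\sqrt2\int_0^tS(-\tau)dw$ and a continuous process of finite variation in $H^s$. With $\Psi(t,x)=S(-t)P(S(t)x)$, the process
\[
\mathcal Z(t)=J_t^{-1}P(v(t))=K_t\Psi(t,\tilde v(t))
\]
takes values in $\mathcal R$. For a partition $(t_j)$ of $[0,t]$, the sum
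\[
\sum_j\big(\mathcal Z(t_{j+1})-\mathcal Z(t_j)\big)\la w(t_{j+1})-w(t_j),e\ra
\]
therefore lies in $\mathcal R$. Writing $K_j=K_{t_j}$ and $\tilde v^j=\tilde v(t_j)$, split the increment of $\mathcal Z$ as
\begin{multline*}
(K_{j+1}-K_j)\Psi(t_{j+1},\tilde v^{j+1})+K_j\big[\Psi(t_{j+1},\tilde v^j)-\Psi(t_j,\tilde v^j)\big]\\
+K_j\big[\Psi(t_{j+1},\tilde v^{j+1})-\Psi(t_{j+1},\tilde v^j)\big].
\end{multline*}
Let the mesh tend to $0$. The first part contributes nothing, by finite variation. The second part is measurable at time $t_j$ and tends to $0$ uniformly in $j$, since $\Psi$ is continuous and $\tilde v$ has compact range. So it contributes a martingale whose quadratic variation tends to $0$. By Taylor's formula in $x$, the contribution of the third part converges in probability to
\[
\sqrt2\int_0^tJ_\tau^{-1}DP(v(\tau))e\,d\tau .
\]
This integral thus lies in $\mathcal R$ for all rational $t$. Its integrand is continuous, so the integrand lies in $\mathcal R$ as well.

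\textbf{Step 2.} Generation of all modes.

Let $\mathcal W$ be the space of sine polynomials that are reachable as constant maps. If $h\in\mathcal W$, differentiating $J_t^{-1}h$ in $t$ shows that $i\Delta h+DB(\cdot)h$ is reachable. Applying Step 1 twice, $D^3B(\cdot)(h,e_1,e_1)$ is reachable. This map equals $2i\lambda e_1^2(2h+\bar h)$, up to a real multiple of $ih$ and a map with values in $V_N$. So $\mathcal W$ satisfies the hypothesis of Lemma \ref{sat} and contains all sine polynomials. Taking $t=0$ gives $\mathcal R=L^2$. \qed

\begin{thebibliography}{99}
\bibitem{AS} A. Agrachev, A. Sarychev, Navier--Stokes equations: controllability by means of low modes forcing, J. Math. Fluid Mech. 7 (2005).
\bibitem{AmS} Z. Ammari, V. Sohinger, Gibbs measures as unique KMS equilibrium states of nonlinear Hamiltonian PDEs, arXiv:2102.12202.
\bibitem{BBPS} J. Bedrossian, A. Blumenthal, S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, arXiv:2007.15827.
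\bibitem{BL} J. Bedrossian, K. Liss, Stationary measures for stochastic differential equations with degenerate damping, arXiv:2206.02240.
\bibitem{BR} P. Bickel, Y. Ritov, Estimating integrated squared density derivatives: sharp best order of convergence estimates, Sankhy\=a A 50 (1988).
\bibitem{Bo} J. Bourgain, Periodic nonlinear Schr\"odinger equation and invariant measures, Comm. Math. Phys. 166 (1994).
\bibitem{CFL} E. Carlen, J. Fr\"ohlich, J. Lebowitz, Exponential relaxation to equilibrium for a one-dimensional focusing non-linear Schr\"odinger equation with noise, arXiv:1409.2327.
\bibitem{CHW} C. Chen, J. Hong, X. Wang, Approximation of invariant measure for damped stochastic nonlinear Schr\"odinger equation via an ergodic numerical scheme, arXiv:1509.09148.
\bibitem{CXZ} Y. Chen, S. Xiang, Z. Zhang, Exponential mixing for nonlinear Schr\"odinger equations perturbed by bounded degenerate noise, arXiv:2604.05911.
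\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, Sharp global well-posedness for KdV and modified KdV on $\mathbb R$ and $\mathbb T$, J. Amer. Math. Soc. 16 (2003).
\bibitem{CEHR} N. Cuneo, J.-P. Eckmann, M. Hairer, L. Rey-Bellet, Non-equilibrium steady states for networks of oscillators, arXiv:1712.09413.
\bibitem{DO} A. Debussche, C. Odasso, Ergodicity for a weakly damped stochastic non-linear Schr\"odinger equation, J. Evol. Equ. 5 (2005).
\bibitem{Du} T. Duncan, On the calculation of mutual information, SIAM J. Appl. Math. 19 (1970).
\bibitem{FFL} J. Fritz, T. Funaki, J. Lebowitz, Stationary states of random Hamiltonian systems, Probab. Theory Related Fields 99 (1994).
\bibitem{GG} P. G\'erard, S. Grellier, On a damped Szeg\H o equation, arXiv:1912.10933.
\bibitem{GR} F. Gozzi, F. Russo, Weak Dirichlet processes with a stochastic control perspective, Stochastic Process. Appl. 116 (2006).
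\bibitem{LMW} J. Lebowitz, P. Mounaix, W.-M. Wang, Approach to equilibrium for the stochastic NLS, Comm. Math. Phys. 321 (2013).
\bibitem{LLS} R. Liu, K. Lu, L. Shi, Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise, arXiv:2609.08645.
\bibitem{NP} V. Nersesyan, T. Pan, Polynomial mixing for the weakly damped stochastic nonlinear Schr\"odinger equation on the whole space, arXiv:2609.08935.
\bibitem{RT} L. Rey-Bellet, L. Thomas, Low regularity solutions to a gently stochastic nonlinear wave equation in nonequilibrium statistical mechanics, arXiv:math-ph/0312072.
\bibitem{Z} A. Zygmund, On Fourier coefficients and transforms of functions of two variables, Studia Math. 50 (1974).
\end{thebibliography}

\end{document}
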